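\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\So}{{\cal S}}
\newcommand{\p}{\partial}
\newcommand{\N}{{\mathbf N}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\fin}{\ \rule{1.5mm}{2.5mm}\medskip}
\newtheorem{re}{Remark}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Bispectral Schr\"odinger operators\\ in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the bispectral problem of Duistermaat and Gr\"unbaum for the
operators $\Delta-u$ in any number of variables, $u$ being an arbitrary
real analytic potential given on an open set. Such an operator is
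bispectral exactly when $u$ is the Calogero-Moser potential of a
generalized locus configuration of hyperplanes, plus an affine function
whose gradient is parallel to these hyperplanes.

We deduce that the Calogero-Moser operator of a central configuration,
with arbitrary complex multiplicities, has a complete set of integrals with
constant principal symbols only if the configuration is a generalized locus
configuration. This is the converse of a theorem of Berest and Chalykh.
\end{abstract}

\section{Introduction}

In 1986, Duistermaat and Gr\"unbaum \cite{DG} found all operators
$d^2/dx^2-u$ with a family of eigenfunctions that also solves a
differential equation in the spectral parameter. Their list consists of the
affine potentials, the Bessel potentials, the rational solutions of the
Korteweg-de Vries equation, and a family of even rational functions.

Other classifications in one variable have followed, for instance for
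commutative algebras of rank one, \cite{W}, and for orthogonal polynomials,
\cite{CS}. In several variables there is a rich supply of examples: the
Calogero-Moser operators of Coxeter groups, \cite{OP,CV,Be}, the locus
configurations of Chalykh, Feigin and Veselov, \cite{CFV}, and the
generalized locus configurations of Berest and Chalykh, \cite{BC}, which
comprise both. Necessary conditions have been obtained from the existence
of a Baker-Akhiezer function or of an operator intertwining $\Delta-u$ with
$\Delta$, \cite{CFV,BV}, assumptions that already fail for the generic
Bessel potential. Taniguchi \cite{T} derived reflection symmetries, at
poles of non-integral multiplicity, from the existence of commuting
operators. We know of no classification of bispectral Schr\"odinger
operators in dimension $n>1$.

Our aim is to give one. We show that a real potential, of which only local
analyticity is assumed, is bispectral if and only if
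\[u(x)=c+a\cdot x+\sum_{H\in\A}\frac{k_H(k_H+1)}{s_H(x)^2},\]
where $\A$ is a finite set of complex affine hyperplanes $s_H=0$ parallel
to $a$, and where $u$ is symmetric about each $H$, exactly if $k_H$ is not
an integer and up to order $2k_H$ if it is (Theorem \ref{main}). The same
symmetry conditions turn out to characterize the completely integrable
Calogero-Moser operators of central configurations (Corollary \ref{CM}).
For given multiplicities they form a finite system of algebraic equations
for the hyperplanes. Listing its solutions is a separate problem, which we
do not treat.

The guiding idea comes from Grabowski and Poncin \cite{GP}. They recognize
the functions among the differential operators by the local nilpotency of
their adjoint action, and they test this property in the classical limit,
on a Hamiltonian vector field. In particular, no operator of positive order
acts nilpotently on every smooth function. Now a bispectral operator does
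act nilpotently on many functions, as was observed in \cite{DG}. The
principal symbol shows only that these functions are polynomials. But
$\Delta-u$ has other classical limits, at infinity and at the poles of $u$,
in which the potential survives, and in each of them one well chosen
trajectory is enough to restrict $u$.

The first part of the paper contains the necessary conditions, which are
the new contribution. Section 2 fixes the notions. In Section 3 we prove
that $u$ is rational, with poles on hyperplanes. The classical limits are
exploited in Section 4, and the symmetry conditions are derived in
Section 5.

The second part, Sections 6 and 7, deals with sufficiency and draws the
conclusions. Sufficiency is in substance due to \cite{CFV,BC}. We prove it
in the form that we need, so that no argument depends on the papers quoted.

\section{Definitions and tools}

We equip $\C^n$ with the bilinear form $x\cdot y=\sum x_iy_i$, and we write
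$\Delta=\sum\p_i^2$ and $\N=\{0,1,\ldots\}$. Throughout,
\[L=\Delta-u,\]
where $u$ is holomorphic on a domain $\Omega\subset\C^n$. The potential is
\textit{real} if it takes real values on a non-empty open subset of $\R^n$
contained in $\Omega$.

The operator $L$ is \textit{bispectral} if, after shrinking $\Omega$, there
are a domain $\Lambda$ in some $\C^m$ and a non-zero holomorphic function
$\psi(x,\lambda)$ on $\Omega\times\Lambda$ such that
\begin{equation}\label{bisp}
L\psi=\mu(\lambda)\psi,\qquad B_j\psi=f_j(x)\psi\quad(1\le j\le n).
\end{equation}
Here $\mu$ and the $f_j$ are holomorphic functions,
$df_1\wedge\ldots\wedge df_n\not\equiv0$, and the $B_j$ are holomorphic
differential operators on $\Lambda$.

Set $\ad_LD=[L,D]$ and let $\Nil(L)$ be the set of holomorphic functions
$f$ such that $\ad_L^Nf=0$ for some $N$. It is an algebra, since $\ad_L$ is
a derivation. We say that $L$ satisfies the \textit{ad-condition} if
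$\Nil(L)$ contains $n$ functions whose Jacobian is not identically zero.

\begin{prop}\label{adc}
A bispectral operator satisfies the ad-condition.
\end{prop}
\textit{Proof.} As in \cite{DG}, equations (\ref{bisp}) give
$(\ad_L^Nf_j)\psi=[\ldots[B_j,\mu],\ldots,\mu]\psi$, with $N$ brackets.
This vanishes when $N$ exceeds the order of $B_j$. It remains to see that
no non-zero differential operator $D$ on $\Omega$ kills $\psi$. Take such a
$D$ of least order. Since $Df_j\psi=B_jD\psi=0$, the operators $[D,f_j]$
kill $\psi$ and are therefore zero. The $df_j$ being generically
independent, $D$ has order $0$, which is absurd.\fin

Represent $D=\sum a_\alpha(x)\p^\alpha$ by its total symbol
$\sum a_\alpha(x)\xi^\alpha$. By the Leibniz rule, $\ad_L$ acts on total
symbols as
\begin{equation}\label{ad}
\ad_L=2\,\xi\cdot\p_x+\Delta_x+\sum_{\alpha\ne0}
\frac{\p^\alpha u}{\alpha!}\,\p_\xi^\alpha .
\end{equation}
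The part of degree $N$ in $\xi$ of $\ad_L^Nf$ is $(2\xi\cdot\p_x)^Nf$. Thus
$\ad_L^Nf=0$ forces $f$ to be a polynomial of degree less than $N$. So
$\Nil(L)$ is a subalgebra of $\C[x]$, it does not change when $\Omega$ is
shrunk, and the ad-condition says that its transcendence degree is $n$.

The classical counterpart of (\ref{ad}) is the Hamiltonian vector field
\[T_u=2\,\xi\cdot\p_x+\nabla u\cdot\p_\xi .\]
By a \textit{trajectory} of $u$ we mean a local holomorphic solution of
$\ddot x=2\nabla u(x)$. If $T_u^Nf=0$, then $f(x(t))$ is a polynomial of
degree less than $N$ for every trajectory.

\begin{lem}\label{limit}
Let $u$ be rational and $f\in\Nil(L)$. Let $g_\tau$ be affine maps whose
linear parts multiply the bilinear form by $\tau^2$. Assume that, as $\tau$
tends to $0$ or to $\infty$, there are non-zero constants
$\hbar=\hbar(\tau)\to0$ and $\kappa(\tau)$ such that
\[\hbar^2\tau^2\,u\circ g_\tau\to u_0,\qquad \kappa\,f\circ g_\tau\to f_0,\]
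uniformly on some open ball, with $u_0$ and $f_0$ rational. Then a power of
$T_{u_0}$ kills $f_0$.
\end{lem}
\textit{Proof.} If $\ad_L^Nf=0$, the same relation holds for
$\Delta-\tau^2u\circ g_\tau$ and $\kappa f\circ g_\tau$. Write (\ref{ad})
for this operator, replace $\xi$ by $\xi/\hbar$, and multiply by $\hbar$.
With $u_\tau=\hbar^2\tau^2u\circ g_\tau$, the result is
\[2\,\xi\cdot\p_x+\hbar\Delta_x+\sum_{\alpha\ne0}\hbar^{|\alpha|-1}
\frac{\p^\alpha u_\tau}{\alpha!}\,\p_\xi^\alpha .\]
In the limit, $T_{u_0}^Nf_0=0$.\fin

The \textit{highest form} of a non-zero polynomial is its homogeneous part
of top degree. Its \textit{lowest form} at a point is the first non-zero
homogeneous part of its Taylor expansion there.

\begin{lem}\label{forms}
If $L$ satisfies the ad-condition, there are $n$ algebraically independent
polynomials among the highest forms of the elements of $\Nil(L)$. The same
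holds for their lowest forms at any given point.
\end{lem}
\textit{Proof.} The elements of $\Nil(L)$ of degree at most $d$ make up a
space of dimension at least $cd^n$, for some $c>0$. Their highest (or
lowest) forms span a space of the same dimension, consisting of polynomials
of degree at most $d$. If the claim failed, a non-zero polynomial vector
field would kill all these spaces. Restriction to a hyperplane that is
transversal to this field at some point would be injective on them, and
their dimension would be $O(d^{n-1})$.\fin

An affine hyperplane $H$ is \textit{isotropic} if its normal vector $\nu$
satisfies $\nu\cdot\nu=0$. Otherwise it has an affine equation $s_H=0$ with
$\nabla s_H\cdot\nabla s_H=1$, unique up to sign, and a reflection
$r_H(x)=x-2s_H(x)\nabla s_H$. A \textit{configuration} $\A$ is a finite,
possibly empty, set of non-isotropic hyperplanes $H$ with
\textit{multiplicities} $k_H\in\C$. It is \textit{central} if all its
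hyperplanes contain $0$. Its potential is
\[u_\A=\sum_{H\in\A}k_H(k_H+1)\,s_H^{-2}.\]
As only $k_H(k_H+1)$ matters, we assume that $k_H\ne0$ and
$\operatorname{Re}k_H\ge-\frac12$.

A rational function $g$ is \textit{quasi-invariant} if, for every $H\in\A$,
\begin{itemize}
\item $g\circ r_H=g$, when $k_H\notin\Z$;
\item $g\circ r_H-g$ vanishes along $H$ to order at least $2k_H+1$, when
$k_H\in\Z$.
\end{itemize}
We denote by $Q(\A)$ the algebra of quasi-invariant polynomials, and we
call $\A$ a \textit{locus configuration} if $u_\A$ is quasi-invariant. For
integral multiplicities this is the notion of \cite{CFV}. In general it is
that of \cite{BC}, and we drop the word ``generalized''.

\medskip\noindent
\textbf{Example 1} The mirrors of a finite Coxeter group, with invariant
multiplicities, form a locus configuration. So do the points $0,1,-1$ of
$\C$ with multiplicities $-\frac12,1,1$, which give a member of the even
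family of \cite{DG}.

\medskip\noindent
\textbf{Example 2} Let $z=x_1+ix_2$ and $w=x_1-ix_2$ on $\C^2$, and let
$L=4\p_z\p_w-g(z)$ for any polynomial $g$. Then $\ad_L$ maps
$z\mapsto4\p_w\mapsto0$ and $w\mapsto4\p_z\mapsto4g'(z)$, so that
$\Nil(L)=\C[x]$. Such degenerate complex potentials do not exist in one
variable. They are the reason for the reality assumption in Theorem
\ref{main}.

\section{Algebraic nature of the potential}

In one variable, rationality is proved in \cite{DG}. The use of residues
along lines to straighten the poles goes back to \cite{BV}.

\begin{theo}\label{rat}
If $L$ satisfies the ad-condition, then
\begin{equation}\label{dec}
u=P+\sum_H\frac{N_H}{\ell_H^{\,j_H}},\qquad \deg N_H\le j_H-2,
\end{equation}
where $P$ and the $N_H$ are polynomials, and the sum runs over finitely
many distinct affine hyperplanes $H=\{\ell_H=0\}$.
\end{theo}
\textit{Proof.} (i) Let $f\in\Nil(L)$, $T=2\xi\cdot\p_x$ and
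$S=\nabla u\cdot\p_\xi$. By (\ref{ad}), the part of degree $N-2$ in $\xi$
of $\ad_L^Nf$ is
\[\binom N2T^{N-2}\Delta^2f+\sum_{i+j=N-1}T^iST^jf .\]
For all large $N$, both this expression and its first term vanish. Hence so
does the sum, which is the derivative at $\varepsilon=0$ of
$T_{\varepsilon u}^Nf$.

Let $x_\varepsilon(t)$ be the trajectory of $\varepsilon u$ that starts at
$x$ with velocity $2\xi$, and let $\eta(t)$ be its derivative in
$\varepsilon$ at $0$. Thus
\[\ddot\eta=2\nabla u(x+2t\xi),\qquad\eta(0)=\dot\eta(0)=0 .\]
We have just shown that $\nabla f(x+2t\xi)\cdot\eta(t)$ is a polynomial in
$t$, of degree bounded independently of $x$ and $\xi$. Apply this to
$f_1,\ldots,f_n\in\Nil(L)$ with Jacobian $J\ne0$, at a point $x\in\Omega$
where $J(x)\ne0$. By Cramer's rule, $J(x+2t\xi)\eta(t)$ is a polynomial of
bounded degree. On the other hand,
\begin{equation}\label{prim}
u(x+2t\xi)=u(x)+\xi\cdot\dot\eta(t).
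\end{equation}
So $J^2u$ is a polynomial of bounded degree on each line through $x$, hence
a polynomial, and $u$ is rational. Moreover, (\ref{prim}) shows that $u$
has no residue on the lines that meet $\Omega\setminus\{J=0\}$.

(ii) Let $Z$ be an irreducible component of the polar divisor of $u$.
Consider the pairs $(x,v)$, where $x\in Z$ is a smooth point of the reduced
polar divisor and $v$ is transversal to $Z$ at $x$. They form a connected
manifold, on which $\operatorname{Res}_{t=0}u(x+tv)$ is holomorphic. This
function vanishes on a non-empty open set by (i), hence everywhere.

Take linear coordinates $(s,y)\in\C\times\C^{n-1}$ in which $Z$ is locally
a graph $s=g(y)$. Up to a holomorphic function,
$u=\sum_{i=1}^jc_i(y)(s-g(y))^{-i}$, with $c_j\ne0$. On the line
$y=y_0+tv'$, $s=g(y_0)+t\,(d_{y_0}g(v')+b)$, where $b\ne0$, we have
\[s-g(y)=bt\,\bigl(1-t\rho(t)/b\bigr),\qquad
\rho(0)=\tfrac12\,d^2_{y_0}g(v',v'),\]
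and $\rho$ does not depend on $b$. The residue is thus a polynomial in
$1/b$, in which the coefficient of $b^{1-2j}$ is
$\binom{2j-2}{j-1}c_j(y_0)\rho(0)^{j-1}$. It follows that $j\ge2$ and that
$g$ is affine. So $Z$ is a hyperplane.

We may now assume that $g=0$. The residue becomes
\[\sum_{i=1}^j\frac{b^{-i}}{(i-1)!}\,(v'\cdot\p_y)^{i-1}c_i(y_0).\]
Therefore $c_1=0$ and $c_i$ is a polynomial of degree at most $i-2$. The
polar part $\sum c_is^{-i}$ has the form required in (\ref{dec}), and
subtracting all the polar parts from $u$ leaves a polynomial.\fin

The \textit{degree} of a rational function is that of its numerator minus
that of its denominator. Since the fractions in (\ref{dec}) have negative
degree, they and $P$ are uniquely determined. If $u$ is real, $P$ is
therefore real and complex conjugation permutes the fractions.

\section{Particular trajectories}

In this section $L$ satisfies the ad-condition, so that $u$ has the form
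(\ref{dec}).

\medskip
\textbf{1.} We begin with an obstruction coming from rectilinear motions.

\begin{lem}\label{line}
Let $u_0$ be rational, and assume that a power of $T_{u_0}$ kills $n$
algebraically independent polynomials $f_1,\ldots,f_n$. Then $u_0$ has no
non-constant trajectory $x(t)=s(t)v$, $v\in\C^n$, with
\[\dot s^2=1+bs^m,\qquad b\ne0,\quad m\in\Z,\quad m\ge2\ \mbox{ or }\ m\le-3.\]
\end{lem}
\textit{Proof.} Each coordinate $x_i$ is a root of a non-zero polynomial
with coefficients in $\C[f_1,\ldots,f_n]$. Along a trajectory with generic
initial point, this gives a linear dependence between the functions
$t^px_i(t)^q$, $0\le p,q\le M$, where $M$ does not depend on the
trajectory. Linear dependence passes to limits, so all trajectories are
algebraic.

For the trajectory of the statement, $t$ would then be an algebraic
function of $s$ with derivative $1/\rho$, where $\rho=\sqrt{1+bs^m}$. Take
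its normalized trace over $\C(s,\rho)$, and then the part that is odd in
$\rho$. We get a primitive $R(s)\rho$ of $1/\rho$, with $R$ rational:
\[(1+bs^m)R'+\tfrac m2\,bs^{m-1}R=1 .\]
A pole of $R$ in $\C\setminus\{0\}$ would be a pole of the left side. At a
zero of $1+bs^m$, this is because the order of the pole is not $\frac12$.
So $R$ is a Laurent polynomial, say with extreme exponents $e_-\le e_+$.
The left side transforms $s^e$ into
\[e\,s^{e-1}+b\,(e+\tfrac m2)\,s^{e+m-1}.\]
If $m\ge2$, the lowest term shows that $e_-\in\{0,1\}$, and then the
highest term is non-zero and has positive exponent. If $m\le-3$, the
highest term shows that $e_+\in\{0,1\}$, and then the lowest term is
non-zero and has negative exponent. Both are impossible.\fin

\textbf{2.} \textit{A non-isotropic pole of $u$ has order $2$.} Suppose
that its order is $j\ge3$. Choose orthonormal affine coordinates $(s,y)$,
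with $s=s_H$, centered at a generic point of the polar hyperplane $H$.
Apply Lemma \ref{limit} with $g_\tau(x)=\tau x$, $\tau\to0$ and
$\hbar^2=\tau^{j-2}$. The limit potential is $u_0=cs^{-j}$, $c\ne0$, and
the limits $f_0$ are the lowest forms. By Lemma \ref{forms}, Lemma
\ref{line} applies to $u_0$. But $y=0$, $\dot s^2=1+4cs^{-j}$ defines a
trajectory, a contradiction. In view of (\ref{dec}), the polar part at $H$
is a constant multiple of $s_H^{-2}$.

\medskip
\textbf{3.} \textit{If $u$ is real, then $\deg P\le1$.} Suppose that $P$
has degree $m\ge2$ and highest form $P_m$. Take $g_\tau(x)=\tau x$,
$\tau\to\infty$ and $\hbar^2=\tau^{-m-2}$. Now $u_0=P_m$ and the $f_0$ are
the highest forms, so Lemma \ref{line} applies again. Let $v$ maximize
$|P_m|$ on the real unit sphere. Then $\nabla P_m(v)=mP_m(v)v\ne0$, and
there is a trajectory $s(t)v$ with $\dot s^2=1+4P_m(v)s^m$. This is a
contradiction.

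\medskip
\textbf{4.} \textit{If $u$ is real, it has no isotropic pole.} Let $H$ be
such a pole. The real and imaginary parts of its normal vector are
orthogonal and of equal length. So there are real Euclidean coordinates in
which $H=\{z=0\}$, where
\[z=x_1+\sqrt{-1}\,x_2,\qquad w=x_1-\sqrt{-1}\,x_2,\qquad
y=(x_3,\ldots,x_n).\]
The polar part at $H$ is a sum of non-zero terms $c_{ij}(y)w^iz^{-j}$ with
$0\le i\le j-2$. The polar part at $\{w=0\}$ is the sum of the conjugate
terms $\bar c_{ij}(y)z^iw^{-j}$. After a generic real translation in $y$,
none of these $c_{ij}$ vanishes at $0$, and every polar hyperplane through
the origin contains $\{z=w=0\}$. Apart from the two just named, these
hyperplanes are of the form $w=bz$, $b\ne0$. They are non-isotropic, and
contribute multiples of $(w-bz)^{-2}$.

Fix the pair $(i,j)$ for which $j-i$ is largest and, subject to this, $i+j$
is largest. Let $0\ne f\in\Nil(L)$. For a sufficiently small
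$\varepsilon>0$, put
\[g_\tau(z,w,y)=(\tau^{1+\varepsilon}z,\tau^{1-\varepsilon}w,\tau y),
\qquad\tau\to0^+ .\]
The chosen term of $u\circ g_\tau$ grows like
$\tau^{-(j-i)-\varepsilon(i+j)}$. It dominates all the other terms, and
also $\tau^{-2}$. Hence Lemma \ref{limit} applies, with
$u_0=c\,w^iz^{-j}$ and $c=c_{ij}(0)$. The limit $f_0$ consists of those
terms $z^pw^qy^\gamma$ of the lowest form of $f$ at $0$ for which $q-p$ is
largest.

The equations of motion are $\ddot z=4\p_wu_0$, $\ddot w=4\p_zu_0$,
$\ddot y=0$. Set
\[\alpha=\frac{1+i}{1+ij},\qquad\beta=\frac{1-j}{1+ij},\]
so that $\alpha-1=i\beta$ and $\beta-1=-j\alpha$. Choose $A$ with
$4cA^{-j-1}=\alpha\beta$. Then
\[z=At^\alpha,\qquad w=t^\beta,\qquad y=y_0\qquad(t>0)\]
is a trajectory for every $y_0$. Note that $\beta<0$ and
$\alpha+\beta\le0$.

Suppose that $q>p$ in $f_0$. Along these trajectories, each term of $f_0$
is a multiple of the negative power $t^{p(\alpha+\beta)+(q-p)\beta}$. Their
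sum is a polynomial in $t$, hence zero. So $f_0(A,1,y_0)=0$ for all $y_0$.
But in $f_0$ the exponent $\gamma$ determines $p$ and $q$, whence $f_0=0$,
which is false.

Thus $q\le p$ in every term of the lowest form of every element of
$\Nil(L)$. Complex conjugation preserves $\Nil(L)$ and exchanges $z$ and
$w$, so that $q=p$. All lowest forms then lie in $\C[zw,y]$, in
contradiction with Lemma \ref{forms}.

\medskip
Together, these three steps prove the next statement.

\begin{theo}\label{shape}
If $u$ is real and $L$ satisfies the ad-condition, then
$u=c+a\cdot x+u_\A$ for some $c\in\R$, some $a\in\R^n$ and some
configuration $\A$.
\end{theo}

\section{Symmetry of the potential at a pole}

Let now $u=c+a\cdot x+u_\A$, with complex data. Fix $H\in\A$, write
$k=k_H$, and take orthonormal affine coordinates $(s,y)$ with $s=s_H$. With
$K=\C(y)$, we have
\[u=k(k+1)s^{-2}+\sum_{i\ge0}v_is^i,\qquad v_i\in K .\]
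Let $q$ be the least odd index with $v_q\ne0$, and $q=\infty$ if there is
none. Quasi-invariance of $u$ at $H$ means $q=\infty$ if $k\notin\Z$, and
$q\ge2k+1$ if $k\in\Z$.

Differential operators with rational coefficients act on the space
$s^kK((s))$ of formal series $\varphi=\sum\varphi_es^e$. The exponents
$e\in k+\Z$ are ordered by their real parts, and the \textit{order} of
$\varphi$ is its least exponent. Setting $\chi(e)=(e-k-1)(e+k)$, we get
\begin{equation}\label{coef}
(L\varphi)_{e-2}=\chi(e)\varphi_e+\Delta_y\varphi_{e-2}
-\sum_{i\ge0}v_i\varphi_{e-2-i}.
\end{equation}

Let $E$ be the space of those $\varphi$ for which the orders of the
$L^j\varphi$, $j\in\N$, are bounded below. It is stable under $L$. It is
also stable under multiplication by any $f\in\Nil(L)$, because
\[L^j(f\varphi)=\sum_i\binom ji(\ad_L^if)L^{j-i}\varphi\]
involves only finitely many operators $\ad_L^if$. By (\ref{coef}), $L$
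lowers the order $e$ by exactly $2$ unless $\chi(e)=0$. So the order of a
non-zero element of $E$ lies in $k+1+2\N$ or in $-k+2\N$.

Let $e_0\in k+\Z$ be a root of $\chi$. If $q$ is finite, define numbers
$\gamma(e)$, $e\in e_0+2\N$, by $\gamma(e_0-2)=0$ and
\begin{equation}\label{rec}
\chi(e+q+2)\,\gamma(e)=1+\chi(e)\,\gamma(e-2),
\end{equation}
for as long as $\chi(e+q+2)\ne0$.

\begin{lem}\label{odd}
Let $F$ be an $L$-stable space of series of order at least $e_0$. Let
$e\in e_0+2\N$, let $\delta\le q+2$ be a positive odd integer, and assume
that $\chi$ does not vanish at $e_0+1,e_0+3,\ldots,e+\delta-2$. Then every
$\varphi\in F$ of order at least $e$ satisfies
\[\chi(e+\delta)\,\varphi_{e+\delta}=
\begin{cases}0&\mbox{if }\delta<q+2,\\
\bigl(1+\chi(e)\gamma(e-2)\bigr)v_q\varphi_e&\mbox{if }\delta=q+2.
\end{cases}\]
\end{lem}
\textit{Proof.} We use induction on $e+\delta$. It gives
$\varphi_{e+\delta'}=0$ for odd $\delta'<\delta$. By (\ref{coef}), the
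coefficient $(L\varphi)_{e+\delta-2}$ therefore equals
$\chi(e+\delta)\varphi_{e+\delta}$ if $\delta<q+2$, and
$\chi(e+\delta)\varphi_{e+\delta}-v_q\varphi_e$ if $\delta=q+2$.

If $e>e_0$, apply the induction hypothesis to $L\varphi$ and the pair
$(e-2,\delta)$. The same coefficient is found to be $0$ in the first case
and $\gamma(e-2)v_q\chi(e)\varphi_e$ in the second. If $e=e_0$, it
vanishes: for $\delta=1$ because $L\varphi\in F$, and for $\delta>1$ by the
induction hypothesis for $L\varphi$ and the pair $(e_0,\delta-2)$. Since
$\chi(e_0)=0$, the formula follows in all cases.\fin

\begin{prop}\label{even}
Let $L$ satisfy the ad-condition. Assume that $k\notin\Z$, or that $k\in\Z$
and $q\le2k-1$. Then $q=\infty$, so that the second case does not occur,
and all elements of $\Nil(L)$ are even in $s$.
\end{prop}
\textit{Proof.} (i) We claim that a non-zero element of $E$ of order at
least $k$ has its order in $k+1+2\N$. If $k\notin\Z$, this holds because
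$-k\in k+\Z$ implies that $2k+1$ is even.

If $k\in\Z$, take $F=E$, $e_0=-k$ and $e_*=k-1-q\in-k+2\N$. The polynomial
$\chi$ is negative between $-k$ and $k+1$. By induction, (\ref{rec}) gives
$\gamma(e)<0$ for $-k\le e<e_*$, whence $1+\chi(e_*)\gamma(e_*-2)>0$. As
$\chi(e_*+q+2)=0$, Lemma \ref{odd} shows that $E$ has no element of order
$e_*$. Applying powers of $L$, we see that it has none with order in
$e_*+2\N$. This proves the claim.

(ii) Let $E^+$ consist of the elements of $E$ of order at least $k+1$. It
is stable under $\Nil(L)$, and under $L$ by (i). Since $\chi(e)\ne0$ for
$e>k+1$, we can solve $L\varphi^{(0)}=0$ and
$L\varphi^{(i)}=\varphi^{(i-1)}$ term by term, with $\varphi^{(i)}$ of
order $k+1+2i$. So every order in $k+1+2\N$ occurs in $E^+$. Lemma
\ref{odd}, now with $F=E^+$ and $e_0=k+1$, tells us that an element of
$E^+$ of order $e$ satisfies
\begin{equation}\label{first}
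\varphi_{e+\delta}=0\quad(\delta\mbox{ odd},\ \delta<q+2),\qquad
\varphi_{e+q+2}=\gamma(e)v_q\varphi_e\quad(\mbox{if }q<\infty).
\end{equation}

(iii) Suppose that $q$ is finite. As $\Nil(L)$ has transcendence degree
$n$, it contains a non-zero polynomial $f=f_ds^d+f_{d+1}s^{d+1}+\ldots$
that vanishes on $H$, with $f_d\ne0$ and $d>0$. By (i), $d$ is even. Write
(\ref{first}) for $\varphi$ and for $f\varphi$. We find successively
$f_{d+\delta}=0$ for odd $\delta<q+2$, and then
\[f_{d+q+2}+\gamma(e)v_qf_d=\gamma(e+d)v_qf_d .\]
So $\gamma(e+d)-\gamma(e)$ does not depend on $e\in k+1+2\N$. In other
words $\gamma(e)=\beta e+b(e)$, with $\beta$ constant and $b$ of period
$d$. Insert this in (\ref{rec}) and let $e$ tend to infinity within a class
modulo $d$. The terms in $e^2$ give
\[2(q+3)\beta+b(e)-b(e-2)=0 .\]
Summation over a period yields $\beta=0$, so $b$ is constant. Then
(\ref{rec}) reads $b\,(\chi(e+q+2)-\chi(e))=1$. This is impossible, since
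the bracket has degree $1$ in $e$.

Hence $q=\infty$. By (\ref{first}), $E^+\subset s^{k+1}K[[s^2]]$, so the
elements of $\Nil(L)$ are even.\fin

It remains to look at the case $k\in\Z$, $q\ge2k+1$. Put
\[E_H=\{\varphi\in s^{-k}K[[s]]:\
\varphi_{-k+1}=\varphi_{-k+3}=\ldots=\varphi_{k-1}=0\}.\]
Formula (\ref{coef}) and $\chi(-k)=\chi(k+1)=0$ show that $E_H$ is
$L$-stable, so that $E_H\subset E$. Lemma \ref{odd}, with $F=E$ and
$e=e_0=-k$, gives the opposite inclusion. For $f\in\Nil(L)$ we thus have
$fs^{-k}\in E_H$, which is the quasi-invariance of $f$ at $H$.

\begin{theo}\label{locus}
Let $u=c+a\cdot x+u_\A$, with complex data. If $L$ satisfies the
ad-condition, then $\A$ is a locus configuration, $a\cdot\nabla s_H=0$ for
all $H\in\A$, and $\Nil(L)\subset Q(\A)$.
\end{theo}
\textit{Proof.} We have seen that $u$ and the elements of $\Nil(L)$ are
quasi-invariant. It is enough to show that $a_H=a\cdot\nabla s_H$ vanishes,
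for then $a\cdot x$ is invariant under all $r_H$. Let $s_H=b_1,\ldots,b_m$
be the hyperplanes of $\A$ parallel to $H$, including $H$ itself. Denote
their multiplicities by $k_i$, and set $c_i=k_i(k_i+1)$.

If some $k_i$ is not an integer, the corresponding reflection preserves
$u$, hence its polynomial part, and $a_H=0$. Otherwise $v_1=0$ on each of
these hyperplanes. The non-parallel hyperplanes contribute functions of
negative degree to $v_1$, so
\[a_H=2\sum_{j\ne i}c_j(b_i-b_j)^{-3}\qquad(1\le i\le m).\]
Multiplying by $c_i$ and summing, we get $a_H\sum c_i=0$. All $c_i$ are
positive, so $a_H=0$.\fin

\section{The algebra $\Nil(L)$ of a locus configuration}

Let $\A$ be a locus configuration, $Q=Q(\A)$ and $L=\Delta-u_\A$. We follow
the method of invariant spaces of Chalykh \cite{Ch}, see also \cite{BC}.

The reflections $r_H$ with $k_H\notin\Z$ preserve $u_\A$, hence they
permute the hyperplanes of $\A$ and respect the numbers $k_H(k_H+1)$. The
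group $W$ that they generate is finite. Indeed, it permutes its finitely
many generators by conjugation, so its center has finite index. Its
commutator subgroup is then finite by Schur's theorem, and its
abelianization is generated by finitely many involutions. Now $Q$ contains
\[\C[x]^W\prod_{k_H\in\Z}s_H^{2k_H},\]
and has therefore transcendence degree $n$.

Denote by $\B$ the algebra of differential operators generated by $L$ and
$Q$.

\begin{lem}\label{reg}
The principal symbol of any $D\in\B$ is a polynomial in $x$ and $\xi$.
\end{lem}
\textit{Proof.} We have to exclude a pole along $H\in\A$, and we use the
notation of Section 5.

If $k\in\Z$, both $L$ and $Q$ preserve $E_H$, and
$s^kK[[s]]\subset E_H\subset s^{-k}K[[s]]$. For every $j$, the operator
$s^kD^js^k$ thus preserves $K[[s]]$, so that its coefficients are regular
along $H$. Hence all powers of the principal symbol of $D$ have a pole of
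order at most $2k$, and this symbol has no pole.

If $k\notin\Z$, let $\theta=s\p_s$ and
$L_0=\p_s^2-k(k+1)s^{-2}=s^{-2}\chi(\theta)$. Let ${\cal E}$ be the algebra
generated by $K[[s^2]]$, $\theta$ and the $\p_{y_i}$. We have
$L_0\theta=(\theta+2)L_0$, and
$[L_0,g]=2s^{-1}(\p_sg)\theta+\p_s^2g\in{\cal E}$ for $g\in K[[s^2]]$. So
$\sum_j{\cal E}L_0^j$ is an algebra, and it contains $\B$. Expand
\[D=\sum_{m,\beta}s^{-2m}p_{m,\beta}(\theta)\,\p_y^\beta,\qquad
p_{m,\beta}\in K[\theta].\]
Since $L_0^j=s^{-2j}\chi(\theta)\chi(\theta-2)\cdots\chi(\theta-2j+2)$, the
polynomial $p_{m,\beta}$ is, for $m>0$, divisible by
$\chi(\theta)\cdots\chi(\theta-2m+2)$. It is thus zero or of degree at
least $2m$. Only its leading term can contribute to the principal symbol,
and the symbol of $\theta$ is divisible by $s$. So there is no pole.\fin

Let $\B_d$ be the space of operators in $\B$ all of whose coefficients have
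degree at most $d$. Then
\[\B_d\B_e\subset\B_{d+e},\qquad[\B_d,\B_e]\subset\B_{d+e-1},\qquad
L\in\B_0,\]
and $\B_{-1}=0$ by Lemma \ref{reg}. In the language of \cite{GP}, $\B$ is a
quantum Poisson algebra for this second filtration, and $L$ has become one
of its functions. In particular $\B_0$ is commutative and $\ad_L^{d+1}$
kills $\B_d$. With Theorem \ref{locus}, this gives:

\begin{theo}\label{nil}
For a locus configuration $\A$, the operator $L=\Delta-u_\A$ satisfies the
ad-condition, and $\Nil(L)=Q(\A)$. If $f\in Q(\A)$ has degree $d$ and
highest form $p$, then $\ad_L^df$ has the principal symbol $2^dd!\,p(\xi)$.
All these operators commute with $L$ and with each other.
\end{theo}
The expression $\ad_L^df$ for the integrals is due to Berest \cite{Be}.

\section{Bispectral Schr\"odinger operators}

We keep the assumptions of Section 6 and construct the function $\psi$.

For $D\in\B_d$, let $\sigma_d(D)$ be the homogeneous part of degree $d$ in
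$x$ of the expansion at infinity of the total symbol of $D$. It vanishes
exactly when $D\in\B_{d-1}$. These symbols take products to products and
commutators to Poisson brackets. As $\sigma_0(L)=\xi\cdot\xi$, we have
$(\xi\cdot\p_x)^{d+1}\sigma_d(D)=0$. So $\sigma_d(D)(x+t\xi,\xi)$ is a
polynomial in $t$, and $\sigma_d(D)$, whose denominator depends only on
$x$, is a polynomial.

For $C\in\B_0$ we thus get a polynomial $\hat C(\lambda)$ by substituting
$\lambda\in\C^n$ for $\xi$ in $\sigma_0(C)$. The map $C\mapsto\hat C$ is an
injective homomorphism. For $X\in\B_1$ we write
$\sigma_1(X)=\sum a_i(\xi)x_i$ and set
$\hat X=\sum a_i(\lambda)\p/\p\lambda_i$. Then
\begin{equation}\label{hat}
\widehat{[C,X]}=\hat X(\hat C),\qquad\widehat{[X,Y]}=-[\hat X,\hat Y]
\qquad(C\in\B_0,\ X,Y\in\B_1),
\end{equation}
where $[C,X]$ is regarded as an element of $\B_0$ and $[X,Y]$ as one of
$\B_1$.

By Lemma \ref{forms}, there are $f_1,\ldots,f_n\in Q$, of degrees $d_j$,
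with algebraically independent highest forms $p_j$. Put
$C_j=\ad_L^{d_j}f_j\in\B_0$ and $X_j=\ad_L^{d_j-1}f_j\in\B_1$. Up to
non-zero constants, $\hat C_j=p_j$ and $\hat X_j=\nabla p_j\cdot\p_\lambda$.
Hence $G=\det([C_i,X_j])$ is a non-zero element of $\B_0$.

\medskip
\textit{Joint eigenfunctions.} The ring $\Gamma=\C(x)\otimes\B_0$ acts on
$\C(x)[\p]$ by $(g\otimes C)D=gDC$. It embeds in the field $\C(x,\lambda)$
by $g\otimes C\mapsto g\hat C$. The rank $r$ of this $\Gamma$-module is the
dimension over $\C(x,\lambda)$ of
\[M=\C(x,\lambda)[\p]\Big/\sum_{C\in\B_0}\C(x,\lambda)[\p]\,(C-\hat C).\]
The elements of $\B_0$ have constant principal symbols, by Lemma \ref{reg}.
A basis of $\B_0$ adapted to the order filtration is thus independent over
$\C(x)$, and $r\ge1$. Also $r<\infty$. Indeed, the monomials in
$C_1,\ldots,C_n$ of order at most $N$ are at least $cN^n$ in number, with
$c>0$, while the operators of order at most $N$ have dimension $O(N^n)$
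over $\C(x)$.

In a basis of $M$ formed by classes of monomials $\p^\alpha$, among them
$1$, the equations
\[C\psi=\hat C(\lambda)\psi\qquad(C\in\B_0)\]
become an integrable first-order system of rank $r$ in $x$, with parameter
$\lambda$. Fix a regular point $(x_0,\lambda_0)$ of this system, with $x_0$
on no hyperplane of $\A$ and $\hat G(\lambda_0)\ne0$. The holomorphic germs
of solutions $\psi$ at this point form a free module $\So$ of rank $r$ over
the ring of holomorphic germs at $\lambda_0$.

\medskip
\textit{The action of $\B$.} Let $D\in\B_d$. The $\sigma_1(X_j)$ are linear
coordinates in $x$ over $\C(\xi)$, so $\sigma_d(D)$ is a form of degree $d$
in them. The bracket with $\sigma_0(C_i)$ acts on such forms as
$\sum_j\sigma_0([C_i,X_j])\,\p/\p\sigma_1(X_j)$. By Cramer's rule,
$\sigma_0(G)\,\p/\p\sigma_1(X_j)$ therefore maps $\sigma_e(\B_e)$ into
$\sigma_{e-1}(\B_{e-1})$ for all $e$. Applying $d$ of these operators, we
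see that the coefficients of the form $\sigma_d(DG^d)$ lie in
$\sigma_0(\B_0)$. Hence
\[DG^d\in\sum_{|\beta|=d}X^\beta\B_0+\B_{d-1},\qquad
X^\beta=X_1^{\beta_1}\cdots X_n^{\beta_n}.\]
By induction on $d$, there are functions $h_\beta$, holomorphic at
$\lambda_0$, such that
\begin{equation}\label{act}
D\psi=\sum_{|\beta|\le d}h_\beta(\lambda)X^\beta\psi\qquad
\mbox{for all }\psi\in\So .
\end{equation}
For $d=1$ this reads $D\psi=\sum_jh_jX_j\psi+h_0\psi$, and the construction
gives $\hat D=\sum_jh_j\hat X_j$.

\medskip
\textit{A projectively flat connection.} For $X\in\B_1$, the first formula
of (\ref{hat}) shows that $\nabla_X=\hat X-X$ preserves $\So$. The
$\hat X_j$ are a frame near $\lambda_0$, so the $\nabla_{X_j}$ define a
connection on $\So$. By the case $d=1$ of (\ref{act}), any $\nabla_X$
differs from the covariant derivative along $\hat X$ by a scalar function.
The second formula of (\ref{hat}) gives
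$[\nabla_X,\nabla_Y]=-\nabla_{[X,Y]}$, so the curvature is a scalar
$2$-form. This form is closed, and the connection becomes flat after
subtraction of a local primitive. There are thus a non-zero $\psi\in\So$
and functions $\omega_j(\lambda)$ with
\[X_j\psi=(\hat X_j-\omega_j)\psi\qquad(1\le j\le n).\]
Operators in $x$ commute with operators in $\lambda$. So (\ref{act}) shows
that every $D\in\B$, and in particular every $f\in Q$, acts on $\psi$ as a
differential operator in $\lambda$. Since
$L\psi=(\lambda\cdot\lambda)\psi$, the operator $L$ is bispectral.

\medskip
Finally, add to $u_\A$ a term $c+a\cdot x$, with $a$ real and parallel to
the hyperplanes. The constant only shifts $\mu$. If $a\ne0$, a rotation
turns $a\cdot x$ into $bx_1$, and $\A$ then comes from a locus
configuration $\A'$ in the variables $x'=(x_2,\ldots,x_n)$. Let $\psi'$ be
the function just constructed for $\A'$ (with $\psi'=1$ if $n=1$), and let
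$\varphi\ne0$ solve $\varphi''(t)=bt\varphi(t)$. For
$\psi=\varphi(x_1+\lambda_1)\psi'(x',\lambda')$ we have
\[(\p_1^2-bx_1)\psi=b\lambda_1\psi,\qquad
(b^{-1}\p_{\lambda_1}^2-\lambda_1)\psi=x_1\psi .\]
So the new operator is bispectral too, and all elements of
$Q(\A)=\C[x_1]\otimes Q(\A')$ occur as eigenvalues. They lie in $\Nil(L)$,
by the proof of Proposition \ref{adc}. Combining this with Proposition
\ref{adc} and Theorems \ref{shape} and \ref{locus}, we reach the
classification.

\begin{theo}\label{main}
Let $u$ be a real analytic, real-valued function on a connected open subset
of $\R^n$, $n\ge1$, and let $L=\Delta-u$. The following conditions are
equivalent:
\begin{description}
\item{(a)} $L$ is bispectral;
\item{(b)} $L$ satisfies the ad-condition;
\item{(c)} there are a locus configuration $\A$ in $\C^n$, a constant
$c\in\R$, and a vector $a\in\R^n$ parallel to all hyperplanes of $\A$, such
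that
\[u(x)=c+a\cdot x+\sum_{H\in\A}\frac{k_H(k_H+1)}{s_H(x)^2}.\]
\end{description}
In this case $\Nil(L)=Q(\A)$, and $\psi$ can be chosen so that every
element of $Q(\A)$ is the eigenvalue of a differential operator in the
spectral parameter.
\end{theo}

\begin{re}
{\rm In the proof of necessity, reality entered only in steps 3 and 4 of
Section 4. A complex bispectral potential always has the form (\ref{dec}).
Among the complex potentials (\ref{dec}) with constant $P$ and no isotropic
pole, the bispectral ones are again exactly the $c+u_\A$, with $\A$ a locus
configuration. We do not classify the other complex potentials, such as
those of Example 2.}
\end{re}

For homogeneous potentials, the ad-condition is equivalent to complete
integrability in the sense usual for Calogero-Moser systems. This leads to
our last result, whose ``if'' part is the theorem of \cite{BC}.

\begin{cor}\label{CM}
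Let $u$ be either the potential of a central configuration in $\C^n$, with
arbitrary complex multiplicities, or a real analytic, real-valued function
that is homogeneous of degree $-2$. Then $L=\Delta-u$ commutes with $n$
differential operators having constant and algebraically independent
principal symbols if and only if $u$ is the potential of a central locus
configuration. The $n$ operators can then be chosen to commute with each
other.
\end{cor}
\textit{Proof.} By homogeneity, $L$, $x\cdot x$ and $x\cdot\p+\frac n2$
span a copy of $sl_2$. Write $e,f,h$ for their adjoint actions. By the
Poincar\'e-Birkhoff-Witt theorem and a comparison of weights, $e^{d+1}f^d$
is a linear combination of monomials $f^ih^je^{i+1}$. Let $C$ commute with
$L$ and have a constant principal symbol $p(\xi)$ of degree $d$. Then
$eC=0$ and $f^dC=(-2)^dd!\,p(x)$, whence $p\in\Nil(L)$. So $n$ such
operators with independent symbols yield the ad-condition. Theorems
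\ref{shape} and \ref{locus} apply, and homogeneity forces $\A$ to be
central, $c=0$ and $a=0$. The converse and the last assertion follow from
Theorem \ref{nil} and Lemma \ref{forms}.\fin

\end{document}
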